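\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}
\setlist{itemsep=2pt,topsep=4pt,parsep=0pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\GSE}{\chi_{\mathrm{GSE}}}
\newcommand{\cB}{\mathcal B}

\title[Depinning in half-space polynuclear growth]
{Half-space polynuclear growth:\\
a sharp depinning transition for general boundary nucleation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

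\begin{abstract}
We study half-space polynuclear growth in which additional islands of random
height $\xi$ are created at rate $c$ at random positions near the wall. The
law of the positions and heights is general, and no exact formula is available.
We prove that there is a single critical rate $0<c_*<\infty$. For every
$c<c_*$ the additional islands are invisible on the KPZ scale, uniformly in the
initial profile. The droplet then has GSE Tracy--Widom fluctuations, and the
model converges to the half-space KPZ fixed point and directed landscape. For
every $c>c_*$ the fluctuations are Gaussian. At $c_*$ they have order $t^{1/3}$
and are not GSE; we do not identify their law. The only condition on the
heights is $\PP(\xi>x)=o(x^{-3})$, and it is necessary. We also find the
variance up to constants, uniformly through the transition, and bound the order
of the transition from both sides. The main tool is a Hardy inequality for last
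passage percolation.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Overview}
A directed path in a random half-plane with an attractive wall either stays
bound to the wall or escapes into the bulk. Kardar~\cite{Kar85} predicted by a
replica computation that the change takes place at a strictly positive
attraction. For a growing surface, this \emph{depinning transition} separates a
phase in which the bulk sets the speed from a phase in which the boundary does.

Baik and Rains~\cite{BR01} proved the prediction for increasing subsequences of
random involutions. Their model is the half-space polynuclear growth (PNG)
droplet with unit nucleations of rate $c$ at the wall. The height at the wall
has GSE Tracy--Widom fluctuations for $c<1$, GOE fluctuations for $c=1$, and
Gaussian fluctuations for $c>1$. Sasamoto and Imamura~\cite{SI04} found spatial
multipoint laws for the droplet. The same three regimes have since been
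obtained for exponential last passage percolation~\cite{BBCS18}, the log-gamma
polymer and the KPZ equation~\cite{IMS22}, and ASEP~\cite{He24}.

General initial data were treated more recently. Zhang~\cite{Zha24} solved
half-space TASEP and obtained the transition probabilities of the half-space
KPZ fixed point. Dauvergne and Zhang~\cite{DZ26} constructed the half-space
directed landscape. Chen and Zhang~\cite{CZ26} proved a Fredholm--Pfaffian
formula for half-space PNG with any rate $c$ and general initial profile, and
Chen~\cite{Che26} used it to show that PNG converges to these two limits.

All of these results need a boundary that is matched exactly to the bulk. In
\cite{CZ26}, for example, the backward equation closes because a nucleation of
height one, placed exactly at the wall, changes the hitting kernel by a
particular rank-one operator. No formula is known if the islands have height
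two, or if they appear at distance one from the wall. The phase diagram is
nevertheless expected to be insensitive to such details.

In the bound phase this is understood. For half-space lattice polymers and last
passage percolation with general weights, Ginsburg~\cite{Gin24} proved Gaussian
fluctuations under the hypothesis that the boundary increases the speed. In the
unbound phase we know of no limit theorem beyond boundaries that are dominated
by a solvable one. The difficulty is that a boundary which leaves the speed
unchanged may still contribute on the scale $t^{1/3}$, as the solvable wall with
$c=1$ does. One has to show that this cannot happen on an interval of rates.
Such questions are delicate. For a line defect in full space, the slow bond
problem, the critical rate is zero~\cite{BSS14} and the transition has infinite
order~\cite{SSZ24}.

In this paper we prove that the half-space transition is sharp for a general
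boundary layer. The GSE law and the corresponding fixed point and landscape
limits hold at every rate below the critical one, under an optimal tail
condition.

\subsection{The half-space PNG model with a boundary layer}\label{subsec:model}
\paragraph{\textbf{Dynamics.}}
Fix $R\ge1$ and a probability measure $\nu$ on $[0,R)\times(0,\infty)$. We
write $\xi$ for the second coordinate of a sample from $\nu$. Space-time points
are written $(s,x)$, with $s$ the time. There are two independent families of
nucleations.
\begin{enumerate}
\item \emph{Bulk nucleations} have height $1$. They form a Poisson process of
intensity $2\,ds\,dx$ on $\mathbb R\times(0,\infty)$.
\item \emph{Boundary nucleations} occur at the times of a Poisson process of
rate $c\ge0$. Their pairs (position, height) are independent with law $\nu$.
\end{enumerate}
A nucleation raises the profile at its position by its height. During a time
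$s$ without nucleations, a profile $h$ becomes
$x\mapsto\sup\{h(y):y\ge0,\ |y-x|\le s\}$. The model of \cite{BR01,CZ26} is the
case $\nu=\delta_{(0,1)}$. We couple all rates by using the same bulk
nucleations and adding boundary nucleations as $c$ increases. The set
$\mathbb R\times[0,R]$ is called the \emph{layer}. Its outer edge $x=R$ carries
no boundary nucleations.

\paragraph{\textbf{Last passage values.}}
A \emph{path} is a $1$-Lipschitz function $\gamma:[a,b]\to[0,\infty)$. Its
weight $w_c(\gamma)$ is the total height of the nucleations at the points
$(s,\gamma(s))$, $a<s\le b$. Thus $w_0$ counts only bulk nucleations. For points
$p,q$ that can be joined by a path, let $L_c(p;q)$ be the maximal weight of such
a path. A maximizer is a \emph{geodesic}; all maximizers below are chosen
measurably. The height function started from a profile $f$ is
\begin{equation}\label{eq:height}
 h_c(t,x;f)=\sup_{y\ge0,\ |y-x|\le t}
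 \bigl\{f(y)+L_c\bigl((0,y);(t,x)\bigr)\bigr\}.
\end{equation}
For endpoints on the wall we write $L_c(a,b)=L_c((a,0);(b,0))$ and
$L_c(t)=L_c(0,t)$. Then $L_c(t)$ is the height of the droplet at the wall.

\paragraph{\textbf{The speed and the critical rate.}}
Suppose $\E\xi<\infty$. Concatenation gives $L_c(a,d)\ge L_c(a,b)+L_c(b,d)$, so
\begin{equation}\label{eq:speed}
 v(c):=\lim_{t\to\infty}\frac{\E L_c(t)}t=\sup_{t>0}\frac{\E L_c(t)}t .
\end{equation}
We have $v(0)=2$, and $0\le v(c')-v(c)\le(c'-c)\E\xi$ for $c\le c'$. The
\emph{critical rate} is
\[
 c_*:=\sup\{c\ge0:v(c)=2\}.
\]
By continuity of $v$ and \eqref{eq:speed},
\begin{equation}\label{eq:unbound}
 \E L_c(t)\le2t\qquad(t>0,\ c\le c_*).
\end{equation}

\paragraph{\textbf{The gain.}}
We measure the effect of the boundary nucleations by the \emph{gain}
\[
 G_c(a,b):=\max_{p,q}\bigl\{L_c(p;q)-L_0(p;q)\bigr\},\qquad G_c(t):=G_c(0,t).
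\]
The maximum is over all joinable points $p,q$ with times in $[a,b]$. It is
attained because the difference takes finitely many values. By
\eqref{eq:height}, for all profiles $f$, all $x\ge0$ and all $s\in[0,t]$,
\begin{equation}\label{eq:sandwich}
 h_0(s,x;f)\le h_c(s,x;f)\le h_0(s,x;f)+G_c(t).
\end{equation}

\subsection{The depinning transition}
Let $\GSE$ have the GSE Tracy--Widom law, in the normalization of \cite{BR01}.
Our assumption on $\nu$ is
\begin{equation}\label{eq:tail}
 \lim_{x\to\infty}x^3\,\PP(\xi>x)=0 .
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:tail}. Then $0<c_*<\infty$, and the following hold as
$t\to\infty$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $c<c_*$, then $\E G_c(t)=o(t^{1/3})$. In particular,
$t^{-1/3}(L_c(t)-2t)\Rightarrow\GSE$.
\item If $c=c_*$, then $t^{-1/3}(L_c(t)-2t)$ is bounded in $L^2$. Every
subsequential limit stochastically dominates $\GSE$ and has a strictly larger
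mean.
\item If $c>c_*$, then $t^{-1/2}(L_c(t)-v(c)t)$ converges in law to a centered
Gaussian variable of variance $\sigma(c)^2>0$.
\end{enumerate}
Conversely, if \eqref{eq:tail} fails, there is no $c>0$ for which
$t^{-1/3}(L_c(t)-2t)\Rightarrow\GSE$.
\end{theorem}

By \eqref{eq:sandwich}, part (i) applies to all initial profiles at once. We
use the boundary parameter $\rho$ of \cite{DZ26}, for which $\rho=-\infty$ is
the subcritical wall.

\begin{corollary}\label{cor:landscape}
Assume \eqref{eq:tail} and $c<c_*$. Let
$f_\varepsilon:[0,\infty)\to\mathbb Z\cup\{-\infty\}$ be upper semicontinuous
step functions with finitely many steps in each bounded interval. Suppose the
functions $\varepsilon^{1/2}f_\varepsilon(\varepsilon^{-1}\cdot)$ have a common
linear upper bound and converge locally, in the sense of hypographs, to
$\mathfrak f\not\equiv-\infty$. Then
\[
 \varepsilon^{1/2}\bigl[h_c(\varepsilon^{-3/2}t,\varepsilon^{-1}x;
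 f_\varepsilon)-2\varepsilon^{-3/2}t\bigr]
\]
converges in law, locally uniformly in $t>0$ and $x\ge0$, to the half-space KPZ
fixed point with $\rho=-\infty$ started from $\mathfrak f$. Under the same
scaling, the field $L_c(p;q)$ converges locally uniformly in law to the
half-space directed landscape with $\rho=-\infty$.
\end{corollary}

The next theorem describes the passage through $c_*$.

\begin{theorem}\label{thm:near}
Assume \eqref{eq:tail}. There are $C,\lambda<\infty$ such that, for
$0\le c\le c_*+1$ and $t\ge R$,
\begin{equation}\label{eq:variance}
 C^{-1}\le\frac{\Var L_c(t)}{t^{2/3}+t\sqrt{v(c)-2}}\le C,
\end{equation}
and, for $c_*\le c\le c_*+1$,
\begin{equation}\label{eq:order}
 C^{-1}(c-c_*)^{\lambda}\le v(c)-2\le C(c-c_*)^{4/3}.
\end{equation}
\end{theorem}

So the variance crosses over from $t^{2/3}$ to linear growth at times of order
$(v(c)-2)^{-3/2}$. The transition is not of first order and, unlike that of the
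slow bond, it is not of infinite order.

In the solvable case $c_*=1$, and $v(c)=c+c^{-1}$ and $\sigma(c)^2=c-c^{-1}$ for
$c>1$. We expect that for every light-tailed $\nu$ the limit at $c_*$ is GOE
and the exponent in \eqref{eq:order} is $2$. We prove neither statement.

\subsection{Proof strategy and main contributions}
The only fluctuation result used for Theorems~\ref{thm:main} and~\ref{thm:near}
is the one-point theorem of Baik and Rains at $c=0$.

The first new ingredient is Proposition~\ref{prop:hardy}. It says that a path
which returns to the layer after gaps $\ell_1,\ldots,\ell_n$ loses bulk weight
of order $\sum_i\ell_i^{1/3}$, however the return times are chosen. Like Hardy's
inequality, it charges the path on all scales at once. To prove it we glue an
independent half-plane to the other side of the wall. Each excursion can then
be improved with positive probability, although the speed in the whole plane is
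still $2$.

The second is a growth estimate across scales, Proposition~\ref{prop:growth}.
For $c\le c_*$, the boundary repays a path about $T^{1/3}$ for each time block
of length $T$ in which it visits the layer. This repayment, computed on one
scale, must cover the Hardy cost on all larger scales. If the total gain has
order $t^{1/3}$, the cost must therefore grow geometrically as the scale
decreases, and there are at least $t^{1/3+\eta}$ microscopic visits. Any
increase of $c$ then raises the speed. So a gain of order $t^{1/3}$ is possible
only at $c_*$.

Several devices are borrowed. Collecting local improvements on many scales and
concluding by superadditivity is the strategy of Basu, Sidoravicius and
Sly~\cite{BSS14}. We count subsets of the line by their dyadic covers, as
Fr\"ohlich and Spencer do~\cite{FS82}, inside a union bound of the kind used for
greedy lattice animals~\cite{CGGK93}. Finite-size criteria and sprinkling come
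from percolation theory, and the stopping argument in Lemma~\ref{lem:tails} is
that of Hoffmann-J{\o}rgensen~\cite{HJ74}. The lower bound on the variance uses
the projection inequality of~\cite{WA90}. The upper bound in \eqref{eq:order}
is a version of the argument of~\cite{CCFS86}. Theorem~\ref{thm:main}(iii) is
the PNG counterpart of Ginsburg's theorem~\cite{Gin24}; we prove it with
estimates that are uniform down to $c_*$.

\subsection{Outline of the paper}
Section~\ref{sec:gain} contains the basic estimates for the gain. In
Section~\ref{sec:hardy} we prove the Hardy inequality and bound the gain that a
path can collect on the blocks it visits. Section~\ref{sec:sharp} derives the
finite-size criterion and the growth estimate. In Section~\ref{sec:fluct} we
study the variance and prove the main theorems. Appendix~\ref{sec:appendix}
proves a uniform bound on bulk passage values.

\section{The gain from the boundary layer}\label{sec:gain}
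In this section we record what we need about the bulk, and then bound the mean
and the tail of the gain. We assume \eqref{eq:tail} unless we say otherwise.

\subsection{Bulk estimates and chains of boundary nucleations}
In the coordinates $(s-x,s+x)$, the bulk nucleations relevant to $L_0(t)$ and
their mirror images define a uniform fixed-point-free involution. Its number of
two-cycles is Poisson with mean $t^2/2$, and $L_0(t)$ is the length of its
longest increasing subsequence. By \cite{BR01},
\begin{equation}\label{eq:BR}
 t^{-1/3}\bigl(L_0(t)-2t\bigr)\longrightarrow\GSE
 \quad\text{in law and with all moments.}
\end{equation}
The variables $\GSE$ and $L_0(1)$ are unbounded above, and $L_0(t)$ increases
with $t$. Hence
\begin{equation}\label{eq:upper}
 \inf_{t\ge1}\PP\bigl(L_0(t)\ge2t+xt^{1/3}\bigr)>0
 \qquad\text{for every }x\in\mathbb R.
\end{equation}

Define
\[
 X(a,b):=\sup\bigl|L_0\bigl((s,x);(s',x')\bigr)-2(s'-s)\bigr|,
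\]
where the supremum is over joinable points of the layer with
$a\le s\le s'\le b$. The following lemma is proved in
Appendix~\ref{sec:appendix}.

\begin{lemma}\label{lem:X}
There is $C=C(R)$ such that $\|X(0,t)\|_2\le Ct^{1/3}$ for all $t\ge1$.
\end{lemma}

We next show that boundary nucleations can form heavy chains.

\begin{lemma}\label{lem:chain}
For every $B>0$ there are $K\in\mathbb N$ and $\mu_B>0$ with the following
property. Let $p,q$ be points of the layer, with $q$ later than $p$ by at least
$2R+1$. With probability at least $(1-e^{-c\mu_B})^K$, some path from $p$ to $q$
collects boundary nucleations of total height at least $B$. In particular,
$c_*<\infty$.
\end{lemma}
\begin{proof}
Take a point $(z,2y)$ in the support of $\nu$ with $y>0$, and put
$K=\lceil B/y\rceil$. Let $s$ be the time of $p$. Divide $[s+R,s+R+1]$ into
$2K$ equal intervals. Ask that every second interval contain a boundary
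nucleation of height at least $y$, at a position within $1/(4K)$ of $z$. This
event has probability $(1-e^{-c\mu_B})^K$ for some $\mu_B>0$. On it, $K$ such
nucleations lie on one path from $p$ to $q$. Taking $B>2(2R+1)$ and $c$ large
gives $v(c)>2$ by \eqref{eq:speed}.
\end{proof}

From now on we fix an arbitrary $\bar c\ge c_*+1$ and consider rates
$c\le\bar c$. Constants $C$ may depend on $\nu,R,\bar c$ and may change from
line to line. They do not depend on $c$ or on any time parameter.

\subsection{The mean and the tail of the gain}
Let $W(a,b)$ be the total height of the boundary nucleations with times in
$(a,b]$. For an interval $I=[a,b]$ we also write $G_c(I)$, $L_c(I)$ and $X(I)$.
The gain increases with the interval and with $c$, and it depends only on
nucleations with times in $(a,b]$. Cutting a geodesic at time $b$ gives
\begin{equation}\label{eq:subadd}
 G_c(a,d)\le G_c(a,b)+G_c(b,d),\qquad 0\le G_c(a,b)\le W(a,b).
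\end{equation}

The gain can be realized along a single path with both ends on the wall.

\begin{lemma}\label{lem:witness}
For $t\ge2R$ there is a path $\gamma$ from $(0,0)$ to $(t,0)$ such that
\begin{equation}\label{eq:witness}
 w_c(\gamma)\ge2t-3X(0,t)+G_c(R,t-R).
\end{equation}
Moreover, for every division of $[0,t]$ into consecutive closed intervals,
\begin{equation}\label{eq:witness-sum}
 G_c(R,t-R)\le\sum_I G_c(I),
\end{equation}
where the sum is over the intervals during which $\gamma$ meets the layer.
Consequently,
\begin{equation}\label{eq:mean}
 \E G_c(T)\le(v(c)-2)T+CT^{1/3}\qquad(T\ge1).
\end{equation}
\end{lemma}
\begin{proof}
Suppose a geodesic from $p'$ to $q'$ meets the layer, first at $p$ and last at
$q$. It collects no boundary nucleation outside the part from $p$ to $q$, so
\[
 L_c(p';q')\le L_0(p';p)+L_c(p;q)+L_0(q;q')
 \le L_0(p';q')+L_c(p;q)-L_0(p;q).
\]
A geodesic that avoids the layer gains nothing. Thus $G_c(R,t-R)$ is attained
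at points $p,q$ of the layer.

Take an $L_c$-geodesic from $p$ to $q$, and extend it to $(0,0)$ and $(t,0)$ by
$L_0$-geodesics. The resulting path $\gamma$ has weight at least $G_c(R,t-R)$
plus three $L_0$-values between points of the layer. This gives
\eqref{eq:witness}. Cutting the part from $p$ to $q$ at the division points
gives \eqref{eq:witness-sum}. Finally, take expectations in \eqref{eq:witness}
with $t=T+2R$, and use $\E w_c(\gamma)\le v(c)t$ and Lemma~\ref{lem:X}. This
gives \eqref{eq:mean}.
\end{proof}

For $y>0$, let $G_c^y$ be the gain after erasing the boundary nucleations of
height larger than $y$. Let $W^y$ be the total erased height. Then
\begin{equation}\label{eq:truncate}
 G_c^y\le G_c\le G_c^y+W^y .
\end{equation}
By \eqref{eq:tail}, as $y\to\infty$,
\begin{equation}\label{eq:moments}
 \E[\xi;\xi>y]=o(y^{-2}),\qquad \E[\xi^2;\xi>y]=o(y^{-1}).
\end{equation}

\begin{lemma}\label{lem:tails}
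Let $g>0$ and suppose $\E G_c(T)\le g$. Then
\begin{equation}\label{eq:geometric}
 \PP\bigl(G_c^y(T)>n(2g+y)\bigr)\le2^{-n}\qquad(n\in\mathbb N,\ y>0).
\end{equation}
Moreover, $\|G_c(T)\|_2\le C\bigl((v(c)-2)T+T^{1/3}\bigr)$ for $T\ge1$.
\end{lemma}
\begin{proof}
The inequalities \eqref{eq:subadd} also hold for the truncated model. Hence
$s\mapsto G_c^y(a,s)$ is an adapted, nondecreasing, right-continuous step
function with jumps at most $y$. Put $\tau_0=0$ and
\[
 \tau_{i+1}=\inf\{s>\tau_i:G_c^y(\tau_i,s)>2g\}.
\]
Each interval $[\tau_i,\tau_{i+1}]$ has truncated gain at most $2g+y$. By
subadditivity, the event in \eqref{eq:geometric} implies $\tau_n\le T$. The
strong Markov property of the Poisson processes and Markov's inequality give
\[
 \PP(\tau_n\le T)\le\PP(\tau_1\le T)^n=\PP\bigl(G_c^y(T)>2g\bigr)^n\le2^{-n}.
\]

For the last assertion take $y=T^{1/3}$. The truncated gain is bounded by
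\eqref{eq:geometric} and \eqref{eq:mean}. By \eqref{eq:moments}, the compound
Poisson variable $W^y(0,T)$ has mean at most $CT^{1/3}$ and variance at most
$CT^{2/3}$. Now apply \eqref{eq:truncate}.
\end{proof}

\subsection{Comparison with the droplet height}
The gain is a maximum over all endpoints. For Theorem~\ref{thm:main}(ii) we
need to bound it by the droplet height alone.

\begin{lemma}\label{lem:droplet}
Let $c\le c_*$ and fix an integer $M\ge2$. As $T\to\infty$,
\[
 \E G_c(MT)\le M\bigl(\E L_c(T)-\E L_0(T)\bigr)+CT^{1/3}\log M+o(T^{1/3}),
\]
where $C$ does not depend on $M$.
\end{lemma}
\begin{proof}
Let $I=[a,b]$ have length $T>2R$. Let $\pi$ go straight from $(a,0)$ to
$(a+R,R)$, follow a path of maximal bulk weight in $\{x\ge R\}$ to $(b-R,R)$,
and go straight to $(b,0)$. Then $\E w_0(\pi)\ge\E L_0(T-2R)$.

Let $\gamma$ be any path on $I$. The paths $\gamma\wedge\pi$ and
$\gamma\vee\pi$ together collect the same bulk nucleations as $\gamma$ and
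$\pi$, counted with multiplicity. A boundary nucleation on $\gamma$ at a time in
$[a+R,b-R]$ lies on $\gamma\wedge\pi$. The path $\gamma\wedge\pi$ has both ends
on the wall, and $\gamma\vee\pi$ has the same ends as $\gamma$. Therefore
\[
 w_c(\gamma)\le w_0(\gamma\vee\pi)+\Gamma(I),\qquad
 \Gamma(I):=L_c(I)-w_0(\pi)+W(a,a+R)+W(b-R,b)\ge0 .
\]
By \eqref{eq:BR}, $\E\Gamma(I)\le\E L_c(T)-\E L_0(T)+o(T^{1/3})$.

Divide $[0,MT]$ into intervals $I_1,\ldots,I_M$ of length $T$. A geodesic covers
some of them completely and at most two of them in part. Hence
\[
 G_c(MT)\le\sum_{i\le M}\Gamma(I_i)+2\max_{i\le M}G_c^y(I_i)+2W^y(0,MT).
\]
Take $y=T^{1/3}$. The maximum has mean at most $CT^{1/3}\log M$ by
\eqref{eq:mean} and \eqref{eq:geometric}. The last term has mean $o(T^{1/3})$ by
\eqref{eq:moments}.
\end{proof}

\section{A Hardy inequality at the wall}\label{sec:hardy}
We now compare the bulk weight that a path loses by visiting the layer with the
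weight that the boundary can give back. The two sides of the comparison are
Proposition~\ref{prop:dyadic} and Lemma~\ref{lem:selection}. Both apply to paths
chosen with full knowledge of the nucleations.

\subsection{The cost of returning to the layer}

\begin{proposition}[Hardy inequality]\label{prop:hardy}
There are $\alpha>0$ and $C<\infty$ with the following property. For each $t>0$
there is an integrable function $H_t$ of the bulk nucleations, with
$\E H_t\le0$, such that almost surely
\begin{equation}\label{eq:hardy}
 \sum_{i=1}^nL_0(p_{i-1};p_i)+\alpha\sum_{i=1}^n\ell_i^{1/3}\le2t+H_t+Cn
\end{equation}
for all $n$ and all successively joinable points
$(0,0)=p_0,p_1,\ldots,p_n=(t,0)$ of the layer. Here $\ell_i$ is the time between
$p_{i-1}$ and $p_i$.
\end{proposition}
\begin{proof}
Place an independent Poisson process of intensity $2$ on $\{x<0\}$. Write $\PP'$
and $\E'$ for probability and expectation with respect to it alone. Let
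$L^{\mathrm{full}}$ be the maximal number of points of the two bulk processes on
a $1$-Lipschitz path from $(0,0)$ to $(t,0)$ in the whole plane. This is the
length of the longest increasing subsequence of a Poisson sample of mean size
$t^2$. Its expectation is superadditive in $t$ and asymptotic to $2t$
\cite{LS77,VK77}. Hence $\E L^{\mathrm{full}}\le2t$.

Fix the bulk nucleations in $\{x>0\}$, and fix any points $p_i=(s_i,x_i)$ as in
the statement. If $\ell_i\ge2R+1$, let $L_i'$ be the passage value in
$\{x\le0\}$ from $(s_{i-1}+R,0)$ to $(s_i-R,0)$. Otherwise put $L_i'=0$. Between
$p_{i-1}$ and $p_i$ a path may use either side of the wall, so
\begin{equation}\label{eq:two-sides}
 L^{\mathrm{full}}\ge\sum_{i=1}^n\max\{L_0(p_{i-1};p_i),L_i'\}.
\end{equation}

By \eqref{eq:upper} there are constants $\varpi\in(0,1)$ and $C$ such that,
whatever the value of $\ell_i$,
\[
 \PP'(L_i'\ge z_i)\ge\varpi,\qquad z_i:=2\ell_i+\ell_i^{1/3}-C.
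\]
For every real $u$ it follows that
\[
 \E'\max\{u,L_i'\}\ge u+\varpi(z_i-u)_+\ge(1-\varpi)u+\varpi z_i .
\]
Applying $\E'$ to \eqref{eq:two-sides} gives
\[
 \E'L^{\mathrm{full}}-2t\ge(1-\varpi)\Bigl(\sum_iL_0(p_{i-1};p_i)-2t\Bigr)
 +\varpi\Bigl(\sum_i\ell_i^{1/3}-Cn\Bigr).
\]
The left side does not depend on the points $p_i$. This proves \eqref{eq:hardy}
with $\alpha=\varpi/(1-\varpi)$ and $H_t=(\E'L^{\mathrm{full}}-2t)/(1-\varpi)$.
\end{proof}

\subsection{The dyadic form}
Fix $t$. The \emph{blocks of level $j\ge0$} are the $2^j$ consecutive closed
subintervals of $[0,t]$ of length $T_j=2^{-j}t$. Let $\gamma$ be a path from
$(0,0)$ to $(t,0)$. A block is \emph{visited} if $\gamma$ is in the layer at
some time in that block. Let $\cB_j$ be the set of visited blocks of level $j$,
and define
\begin{equation}\label{eq:counts}
 n_j=|\cB_j|,\qquad N_k=\sum_{j=0}^kn_j,\qquad
 V_k=T_k^{1/3}N_k,\qquad U_k=\sum_{j=0}^kV_j .
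\end{equation}
The sequence $n_j$ is nondecreasing, and $V_0=t^{1/3}$. Since
$\sum_{i\ge0}2^{-i/3}<5$,
\begin{equation}\label{eq:U-equivalent}
 \sum_{j=0}^kT_j^{1/3}n_j\le U_k\le5\sum_{j=0}^kT_j^{1/3}n_j .
\end{equation}
We will see that $U_k$ measures the loss on the levels $0,\ldots,k$, and that
$V_k$ measures the repayment on level $k$.

\begin{proposition}\label{prop:dyadic}
There are $\beta\in(0,1]$ and $T_{\mathrm H}<\infty$ such that, if
$T_k\ge T_{\mathrm H}$, every path $\gamma$ from $(0,0)$ to $(t,0)$ satisfies
\begin{equation}\label{eq:dyadic}
 w_c(\gamma)+\beta U_k\le2t+H_t+\sum_{I\in\cB_k}G_c(I).
\end{equation}
\end{proposition}
\begin{proof}
In each $I\in\cB_k$, mark the first and the last time at which $\gamma$ is in
the layer. The marked points $p_0,\ldots,p_n$ of $\gamma$ include its two ends,
and $n\le2n_k$. Consider a gap between consecutive marks. If they are the first
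and last marks of a block $I$, the weight of $\gamma$ on the gap is at most
$L_0(p_{i-1};p_i)+G_c(I)$. On every other gap we have $\gamma\ge R$, so the
weight is at most $L_0(p_{i-1};p_i)$. Proposition~\ref{prop:hardy} now gives
\begin{equation}\label{eq:dyadic-first}
 w_c(\gamma)+\alpha\sum_i\ell_i^{1/3}\le2t+H_t+Cn_k+\sum_{I\in\cB_k}G_c(I).
\end{equation}

For $j\le k$, every block in $\cB_j$ contains a marked time. A gap therefore
overlaps at most two of these blocks in positive length, and
$n_jT_j\le\sum_i\min\{\ell_i,2T_j\}$. By \eqref{eq:U-equivalent},
\[
 U_k\le5\sum_i\sum_{j\le k}\min\{\ell_iT_j^{-2/3},\,2T_j^{1/3}\}
 \le C\sum_i\ell_i^{1/3},
\]
because the inner sum decreases geometrically on both sides of $T_j=\ell_i$.
Finally $n_k\le T_k^{-1/3}U_k$, so the term $Cn_k$ in \eqref{eq:dyadic-first} is
absorbed when $T_k$ is large.
\end{proof}

\subsection{The gain on the visited blocks}
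A path can choose to visit the most favorable blocks. The next lemma bounds the
advantage of this choice. Here and in Lemma~\ref{lem:selection}, $\gamma$ is an
arbitrary random path from $(0,0)$ to $(t,0)$.

\begin{lemma}\label{lem:entropy}
Let $Y_I\ge0$ be independent variables indexed by the blocks of level $j$, with
$\E e^{Y_I}\le2$. Then
\[
 \E\sum_{I\in\cB_j}Y_I\le3\,\E N_j .
\]
\end{lemma}
\begin{proof}
The visited blocks of levels $0,\ldots,j$ form a subtree of the binary tree. It
contains the root and has $N_j$ vertices. The number of such subtrees with $r$
vertices is at most the $r$th Catalan number, hence at most $4^r$. For such a
subtree $\mathcal T$, let $Y(\mathcal T)$ be the sum of $Y_I$ over its vertices
of level $j$. Then
\[
 \E\exp\max_{\mathcal T}\bigl(Y(\mathcal T)-3|\mathcal T|\bigr)
 \le\sum_{r\ge1}(8e^{-3})^r<1 .
\]
By Jensen's inequality the maximum has negative mean.
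\end{proof}

\begin{lemma}\label{lem:selection}
For each $\varepsilon\in(0,1]$ there is $T(\varepsilon)<\infty$ such that, if
$T_k\ge T(\varepsilon)$ and $\E G_c(T_k)\le\kappa T_k^{1/3}$ for some
$\kappa>0$, then
\begin{equation}\label{eq:selection}
 \E\sum_{I\in\cB_k}G_c(I)\le24\bigl(\kappa\,\E V_k+\varepsilon\,\E U_k\bigr).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:tail} and \eqref{eq:moments} we may choose $T(\varepsilon)$ so that
\begin{equation}\label{eq:threshold}
 \bar c\,T\,\PP(\xi>\varepsilon T^{1/3})\le\tfrac14,\qquad
 \bar c\,T\,\E[\xi;\xi>\varepsilon T^{1/3}]\le\varepsilon T^{1/3}
 \qquad(T\ge T(\varepsilon)).
\end{equation}
Put $y_j=\varepsilon T_j^{1/3}$ and apply \eqref{eq:truncate} with $y=y_k$.

\smallskip\noindent\emph{The truncated gains.}
Let $Y_I=G_c^{y_k}(I)/\bigl(4(2\kappa+\varepsilon)T_k^{1/3}\bigr)$. These
variables are independent, and \eqref{eq:geometric} gives
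$\E e^{Y_I}\le\sum_{n\ge1}2^{-n}e^{n/4}<2$. By Lemma~\ref{lem:entropy}, the
truncated gains contribute at most $12(2\kappa+\varepsilon)\E V_k$.

\smallskip\noindent\emph{The erased nucleations.}
Fix $1\le j\le k$. For a block $I$ of level $j$, let $Y_I$ count the boundary
nucleations in $I$ with height in $(y_j,y_{j-1}]$. By \eqref{eq:threshold} it is
Poisson with mean at most $1/4$, so $\E e^{Y_I}\le2$. Every block of $\cB_k$
lies in a block of $\cB_j$. By Lemma~\ref{lem:entropy}, these nucleations
contribute at most
\[
 3y_{j-1}\E N_j\le4\varepsilon\,\E V_j .
\]
The nucleations of height larger than $y_0$ contribute at most
$\E W^{y_0}(0,t)\le\varepsilon V_0$, again by \eqref{eq:threshold}. Altogether
the erased nucleations contribute at most $4\varepsilon\,\E U_k$. Since
$V_k\le U_k$, this proves \eqref{eq:selection}.
\end{proof}

\section{Sharpness of the transition}\label{sec:sharp}
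We use \eqref{eq:dyadic} and \eqref{eq:selection} in two ways. If the gain is
small on one scale, the speed is $2$. If the speed is $2$ and the gain is not
small, a slight increase of the rate raises the speed. Throughout this section,
\[
 \kappa_0:=\beta/48,\qquad T_*:=\max\{T_{\mathrm H},\,T(\kappa_0),\,2R+1\}.
\]

\subsection{A finite-size criterion}

\begin{proposition}\label{prop:criterion}
If $\E G_c(T)\le\kappa_0T^{1/3}$ for some $T\ge T_*$, then $v(c)=2$.
Consequently $c_*>0$, and
\begin{equation}\label{eq:critical-gain}
 \E G_{c_*}(T)\ge\kappa_0T^{1/3}\qquad\text{for all }T\ge T_* .
\end{equation}
\end{proposition}
\begin{proof}
Take $t=2^kT$ and let $\gamma$ be a geodesic for $L_c(t)$. Take expectations in
\eqref{eq:dyadic} and apply Lemma~\ref{lem:selection} with
$\kappa=\varepsilon=\kappa_0$. This gives
\[
 \E L_c(t)+\beta\,\E U_k\le2t+48\kappa_0\,\E U_k .
\]
So $\E L_c(t)\le2t$ for every $k$, and $v(c)=2$.

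For fixed $T$, the function $c\mapsto\E G_c(T)$ vanishes at $0$ and is Lipschitz
with constant $T\E\xi$. The criterion therefore holds for small $c>0$. If
\eqref{eq:critical-gain} failed, the criterion would hold for some $c>c_*$,
contrary to the definition of $c_*$.
\end{proof}

\subsection{Growth of the number of visits}

\begin{proposition}\label{prop:growth}
There are $\eta>0$ and $K,C<\infty$ with the following property. For every
$\delta>0$ there is $t_0(\delta)$ such that, if
\[
 c\le c_*,\qquad t\ge t_0(\delta),\qquad \E G_c(t-2R)\ge\delta t^{1/3},
\]
then for all $\theta\in(0,1]$,
\begin{equation}\label{eq:growth}
 \E L_{c+\theta}(t)\ge2t-Ct^{1/3}+C^{-1}\theta^Kt^{1/3+\eta}.
\end{equation}
\end{proposition}
\begin{proof}
Let $\gamma$ be the path of Lemma~\ref{lem:witness}. By Lemma~\ref{lem:X},
\begin{equation}\label{eq:path-weight}
 \E w_c(\gamma)\ge2t-Ct^{1/3}.
\end{equation}
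Let $m$ be the level for which $T_*\le T_m<2T_*$.

\smallskip\noindent
\emph{1. The cost grows geometrically.}
Since $v(c)=2$, \eqref{eq:mean} shows that Lemma~\ref{lem:selection} applies
with the same constant $\kappa$ on all levels $k\le m$. Take expectations in
\eqref{eq:dyadic}, and use \eqref{eq:path-weight} and \eqref{eq:selection} with
$\varepsilon=\kappa_0$. The term $24\kappa_0\E U_k=\frac\beta2\E U_k$ can be
moved to the left side. We obtain a constant $C_1\ge1$, independent of $\delta$,
such that
\begin{equation}\label{eq:recursion}
 \E U_k\le C_1\bigl(t^{1/3}+\E V_k\bigr)\qquad(k\le m).
\end{equation}

Now use \eqref{eq:witness-sum}, and apply \eqref{eq:selection} with
$\varepsilon=\min\{1,\delta/(48C_1)\}$. For $k\le m$ with
$T_k\ge T(\varepsilon)$, \eqref{eq:recursion} gives
\[
 \delta t^{1/3}\le24\kappa\,\E V_k+24\varepsilon\,\E U_k
 \le C\,\E V_k+\tfrac12\delta t^{1/3}.
\]
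So each of these levels has $\E V_k\ge\delta t^{1/3}/C$. Summing over levels, we
find $k_0=k_0(\delta)$ such that $\E U_{k_0}\ge2C_1t^{1/3}$ once $t$ is large.
For $k_0\le k\le m$, the term $C_1t^{1/3}$ in \eqref{eq:recursion} is then at
most $\frac12\E U_k$. Hence
\begin{equation}\label{eq:top-heavy}
 \E U_k\le2C_1\,\E V_k\qquad(k_0\le k\le m).
\end{equation}
As $V_k=U_k-U_{k-1}$, this implies $\E U_k\ge(1+\frac1{2C_1})\E U_{k-1}$. Put
$\eta=\frac12\log_2(1+\frac1{2C_1})$. Since $m=\log_2t+O(1)$, we conclude that
\begin{equation}\label{eq:many}
 \E U_m\ge t^{1/3+\eta}\qquad(t\ge t_0(\delta)).
\end{equation}

\smallskip\noindent
\emph{2. Many short blocks contain two separated visits.}
Write $b_j=\E n_j$. By \eqref{eq:U-equivalent} and \eqref{eq:top-heavy} at
$k=m$,
\[
 \sum_{j\le m}2^{(m-j)/3}b_j\le2C_1\sum_{j\le m}b_j .
\]
On the right, the terms with $2^{(m-j)/3}\ge4C_1$ add up to at most half of the
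left side. The other terms are bounded in number, and each has $b_j\le b_m$.
Therefore
\begin{equation}\label{eq:b}
 \E N_m\le\sum_{j\le m}2^{(m-j)/3}b_j\le C_2b_m
\end{equation}
for a constant $C_2$. Together with \eqref{eq:top-heavy} and \eqref{eq:many},
this gives $b_m\ge t^{1/3+\eta}/C$.

Fix an integer $J$ with $2^{J/3}\ge4C_2$. Then $b_{m-J}\le b_m/4$ by
\eqref{eq:b}. Call a block of level $m-J$ \emph{rich} if it contains at least
three blocks of $\cB_m$. There are at least $2^{-J}(n_m-2n_{m-J})$ rich blocks,
so their expected number is at least $2^{-J-1}b_m$. In a rich block, $\gamma$ is
in the layer at two times that differ by at least $T_m\ge2R+1$.

\smallskip\noindent
\emph{3. Most rich blocks carry bounded weight.}
Put $\Lambda=3\cdot2^{J+2}C_2$. Call a block $I$ of level $m-J$ \emph{heavy} if
the nucleations in $I\times[0,R+T_{m-J}]$, of both kinds, have total height
larger than $B$. These boxes have bounded size. We may therefore fix the
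constant $B$ so that a block is heavy with probability at most $e^{-\Lambda}$.
Apply Lemma~\ref{lem:entropy} to $Y_I=\Lambda\ind_{\{I\text{ heavy}\}}$. By
\eqref{eq:b}, the expected number of visited heavy blocks is at most
\[
 3\Lambda^{-1}\E N_{m-J}\le2^{-J-2}b_m .
\]
So the expected number of blocks that are rich and not heavy is at least
$2^{-J-2}b_m\ge t^{1/3+\eta}/C$.

\smallskip\noindent
\emph{4. Sprinkling.}
In each block that is rich and not heavy, let $p$ and $q$ be the first and last
points of $\gamma$ in the layer. The weight of $\gamma$ between them is at most
$B$.

Condition on the model of rate $c$, and add the independent boundary nucleations
of rate $\theta$. Apply Lemma~\ref{lem:chain} to the added nucleations, with
$B+1$ in place of $B$. With conditional probability at least $\theta^K/C$, some
path from $p$ to $q$ collects added height at least $B+1$. In that case we
replace the part of $\gamma$ between $p$ and $q$ by this path. The replacements
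occur in disjoint time intervals, and each increases the weight by at least one.
Hence
\[
 \E L_{c+\theta}(t)\ge\E w_c(\gamma)+C^{-1}\theta^Kt^{1/3+\eta},
\]
and \eqref{eq:growth} follows from \eqref{eq:path-weight}.
\end{proof}

\section{Fluctuations and proof of the main theorems}\label{sec:fluct}
We first show that $L_c$ is additive up to errors of order $t^{1/3}$, uniformly
in $c$. This gives a central limit theorem, possibly degenerate, at every rate.
We then find the size of its variance and assemble the proofs. We write $\sd$
for the standard deviation.

\subsection{Approximate additivity}
For $a+R\le b\le d-R$, define the \emph{defect}
\[
 D(a,b,d):=L_c(a,d)-L_c(a,b)-L_c(b,d)\ge0 .
\]
Take a geodesic for $L_c(a,d)$. Let $p$ be its last point in the layer at a time
at most $b-R$, and let $q$ be its first point in the layer at a time at least
$b+R$. Between $p$ and $q$ it collects boundary nucleations only during
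$(b-R,b+R]$. Rerouting this part through $o=(b,0)$ gives
\begin{equation}\label{eq:defect}
 \begin{split}
 D(a,b,d)&\le W(b-R,b+R)+L_0(p;q)-L_c(p;o)-L_c(o;q)\\
 &\le W(b-R,b+R)+3X(a,d).
 \end{split}
\end{equation}
In particular, $\|D(a,b,d)\|_2\le C(d-a)^{1/3}$.

\begin{proposition}\label{prop:clt}
For each $c$ there is $\sigma(c)\ge0$ such that, for $t\ge R$,
\begin{equation}\label{eq:mean-sd}
 0\le v(c)t-\E L_c(t)\le Ct^{1/3},\qquad
 \bigl|\sd L_c(t)-\sigma(c)\sqrt t\,\bigr|\le Ct^{1/3}.
\end{equation}
Moreover, $t^{-1/2}(L_c(t)-v(c)t)\Rightarrow\mathcal N(0,\sigma(c)^2)$.
\end{proposition}
\begin{proof}
By \eqref{eq:defect}, $\E L_c(2t)/(2t)\le\E L_c(t)/t+Ct^{-2/3}$. Summing over
the times $2^jt$ proves the first estimate.

Fix $T\ge R$. Cut $[0,t]$ into $n=\lfloor t/T\rfloor$ pieces $I_i$, all of length
$T$ except the last, whose length lies in $[T,2T)$. Split the list of pieces
repeatedly into two consecutive parts, as equally as possible. Splits occur at
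the depths $j$ with $2^j<n$. At depth $j$ we split at most $2^j$ nonoverlapping
intervals, each of length at most $3\cdot2^{-j}t$, and their defects are
independent. Hence
\begin{equation}\label{eq:blocks}
 \sd\Bigl(L_c(t)-\sum_{i\le n}L_c(I_i)\Bigr)
 \le C\sum_{2^j<n}2^{j/2}(2^{-j}t)^{1/3}\le Ct^{1/2}T^{-1/6}.
\end{equation}
With $\sigma_t=t^{-1/2}\sd L_c(t)$, this gives
$\limsup_{t\to\infty}|\sigma_t-\sigma_T|\le CT^{-1/6}$. So $\sigma_t$ has a limit
$\sigma(c)$, and the second estimate follows. Finally, apply the central limit
theorem to the independent variables $L_c(I_i)$, and let $T\to\infty$ in
\eqref{eq:blocks}.
\end{proof}

\subsection{The limiting variance}

\begin{proposition}\label{prop:sigma}
We have $C^{-1}\sqrt{v(c)-2}\le\sigma(c)^2\le C\sqrt{v(c)-2}$.
\end{proposition}
\begin{proof}
Write $v=v(c)$. Since $|L_c(T)-2T|\le X(0,T)+G_c(T)$, Lemmas~\ref{lem:X}
and~\ref{lem:tails} give
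\begin{equation}\label{eq:L2}
 \|L_c(T)-2T\|_2\le C\bigl((v-2)T+T^{1/3}\bigr)\qquad(T\ge1).
\end{equation}
If $v=2$, then $\sigma(c)=0$ by \eqref{eq:L2}. Suppose $v>2$, and define $T$ by
\[
 (v-2)T=AT^{1/3}.
\]
Here $A$ is a constant so large that $T\ge R$ and, by \eqref{eq:mean-sd},
$\E L_c(T)\ge2T+2T^{1/3}$. By \eqref{eq:L2}, $\sd L_c(T)\le CT^{1/3}$. Hence
$\sigma(c)\le CT^{-1/6}$ by \eqref{eq:mean-sd}, which is the upper bound. We
prove the lower bound in two steps.

\smallskip\noindent
\emph{1. All defects have mean at most $CT^{1/3}$.}
We may take $b=0$. Put $\mu=2+T^{-2/3}$ and
\[
 \begin{gathered}
 D_+=\sup_{s\ge0}\{\mu s-L_c(0,s)\},\qquad
 D_-=\sup_{s\ge0}\{\mu s-L_c(-s,0)\},\\
 D_0=\sup_{s,s'\ge0}\{X(-s',s)-T^{-2/3}(s+s')\}.
 \end{gathered}
\]
Let the points $p,q$ in \eqref{eq:defect} have times $-s'$ and $s$. Then
$L_0(p;q)\le\mu(s+s')+D_0$. Also $L_c(o;q)\ge L_c(0,s-R)\ge\mu(s-R)-D_+$, and
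similarly for $L_c(p;o)$. Thus
\[
 D(a,0,d)\le W(-R,R)+2\mu R+D_0+D_++D_- .
\]

We bound $D_0$ by separating the dyadic ranges of $\max\{s,s'\}$. Using
Lemma~\ref{lem:X} and $\E(X-u)_+\le\E X^2/u$, we get
\[
 \E D_0\le\E X(-T,T)+\sum_{j\ge1}
 \E\bigl(X(-2^jT,2^jT)-2^{j-1}T^{1/3}\bigr)_+\le CT^{1/3}.
\]
For $D_+$, let $I_i=[(i-1)T,iT]$. Superadditivity gives
\[
 D_+\le T^{1/3}
 +\sup_{n\ge0}\sum_{i=1}^n\bigl(\mu T+\tfrac12T^{1/3}-L_c(I_i)\bigr)
 +\sum_{n\ge0}\bigl(X(I_{n+1})-\tfrac n2T^{1/3}\bigr)_+ .
\]
The last sum has mean at most $CT^{1/3}$ by Lemma~\ref{lem:X}. The random walk
has steps of mean at most $-\frac12T^{1/3}$ and variance at most $CT^{2/3}$. By
Kingman's inequality~\cite{Kin62}, a random walk with step mean $-u<0$ and step
variance $\varsigma^2$ has expected supremum at most $\varsigma^2/(2u)$. Hence
$\E D_+\le CT^{1/3}$. The same holds for $D_-$ by time reversal.

\smallskip\noindent
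\emph{2. Each interval of length $T$ contributes to the variance.}
Let $I=[a,a+T]\subset[R,t-R]$, and let $\mathcal F_I$ be generated by the
nucleations with times in $I$. We have
\[
 L_c(t)\ge L_c(0,a)+L_c(I)+L_c(a+T,t).
\]
The difference of the two sides is a sum of two defects, so it has mean at most
$CT^{1/3}$. The three terms on the right are independent, and
$\E L_c(I)\le2T+AT^{1/3}$. Therefore
\[
 \E[L_c(t)\mid\mathcal F_I]-\E L_c(t)\ge L_0(I)-2T-CT^{1/3}.
\]
By \eqref{eq:upper}, the left side has variance at least $T^{2/3}/C$. For
nonoverlapping intervals, these centered conditional expectations are
projections of $L_c(t)$ onto orthogonal subspaces of $L^2$. Their variances
therefore add up to at most $\Var L_c(t)$. Letting $t\to\infty$ gives
$\sigma(c)^2\ge T^{-1/3}/C$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:chain} and Proposition~\ref{prop:criterion} give $0<c_*<\infty$.

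(i) Let $c<c_*$ and $\theta=\min\{1,c_*-c\}$. By \eqref{eq:unbound},
$\E L_{c+\theta}(t)\le2t$, so \eqref{eq:growth} is false for all large $t$.
Proposition~\ref{prop:growth} then shows that, for each $\delta>0$,
$\E G_c(t-2R)<\delta t^{1/3}$ for all large $t$. The GSE limit follows from
\eqref{eq:BR} and $0\le L_c(t)-L_0(t)\le G_c(t)$.

(ii) The $L^2$ bound is \eqref{eq:L2}, and the domination follows from
$L_{c_*}\ge L_0$. Combining \eqref{eq:critical-gain} at time $MT$ with
Lemma~\ref{lem:droplet} gives
\[
 \liminf_{T\to\infty}\frac{\E L_{c_*}(T)-\E L_0(T)}{T^{1/3}}
 \ge\frac{\kappa_0M^{1/3}-C\log M}M .
\]
The right side is positive for large $M$. By the $L^2$ bound and \eqref{eq:BR},
every subsequential limit has mean larger than $\E\GSE$.

(iii) This follows from Propositions~\ref{prop:clt} and~\ref{prop:sigma}, since
$\bar c$ is arbitrary.

For the converse, let $c>0$ and suppose $x_n^3\PP(\xi>x_n)\ge\delta>0$ along a
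sequence $x_n\to\infty$. Fix a large $A$ and take $t=(x_n/A)^3$. With probability
at least $1-e^{-c\delta/A^3}-o(1)$, there is a boundary nucleation of height
larger than $At^{1/3}$ at a time in $[R,t-R]$. A path through it gives
\[
 L_c(t)\ge2t-2X(0,t)+At^{1/3}.
\]
The variable $X(0,t)$ is independent of the boundary nucleations, and
Lemma~\ref{lem:X} does not use \eqref{eq:tail}. So for large $A$,
\[
 \limsup_{t\to\infty}\PP\bigl(L_c(t)-2t\ge\tfrac12At^{1/3}\bigr)
 \ge\frac{c\delta}{4A^3}.
\]
For large $A$ this exceeds $\PP(\GSE\ge A/2)$, because $\GSE$ has a finite fourth
moment.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:landscape}]
For $c=0$, both assertions are theorems of Chen~\cite[Section~1.4]{Che26}. On a
compact set of rescaled times, the rescaled fields at rates $c$ and $0$ differ
by at most $\varepsilon^{1/2}G_c(I)$, where $I$ is a deterministic interval of
length $O(\varepsilon^{-3/2})$. This tends to zero in $L^1$ by
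Theorem~\ref{thm:main}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:near}]
The upper bound in \eqref{eq:variance} follows from \eqref{eq:mean-sd} and
Proposition~\ref{prop:sigma}. So does the lower bound when
$(v(c)-2)t\ge At^{1/3}$, for a large constant $A$. In the remaining case
$\E L_c(t)\le2t+At^{1/3}$. Then \eqref{eq:upper} with $x=A+1$ gives
$\Var L_c(t)\ge t^{2/3}/C$, which is the required bound.

For the lower bound in \eqref{eq:order}, let $\theta=c-c_*>0$. By
\eqref{eq:critical-gain}, Proposition~\ref{prop:growth} applies at the rate $c_*$
with $\delta=\kappa_0/2$ and all large $t$. Take $t=A\theta^{-K/\eta}$ with $A$ a
large constant. Then \eqref{eq:growth} gives $\E L_c(t)\ge2t+t^{1/3}$, and hence
$v(c)-2\ge t^{-2/3}$ by \eqref{eq:speed}. This is the bound with
$\lambda=2K/(3\eta)$.

For the upper bound, let $\mathcal N_t$ be the number of boundary nucleations in
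$(0,t]$ at rate $u$. Given $\mathcal N_t$, the law of $L_u(t)$ does not depend on
$u$. Differentiating the Poisson weights and using \eqref{eq:variance}, we obtain
for $c_*\le u\le c$
\[
 \frac{d}{du}\E L_u(t)=\frac{\Cov(L_u(t),\mathcal N_t)}u
 \le\sqrt{t/c_*}\;\sd L_u(t)\le C\bigl(t^{5/6}+t(v(c)-2)^{1/4}\bigr).
\]
Integrate over $u\in[c_*,c]$, divide by $t$, and let $t\to\infty$. This gives
$v(c)-2\le C(c-c_*)(v(c)-2)^{1/4}$, which is the upper bound in
\eqref{eq:order}.
\end{proof}

\appendix
\section{A uniform bound on bulk passage values}\label{sec:appendix}
Here we deduce Lemma~\ref{lem:X} from superadditivity and the fourth moment in
\eqref{eq:BR}.

\begin{proof}[Proof of Lemma~\ref{lem:X}]
We begin with endpoints on the wall. Let
\[
 X^-=\sup_{0\le a\le b\le t}\{2(b-a)-L_0(a,b)\}.
\]
For $k\ge0$ with $2^k\le t$, let $M_k$ be the maximum of $|L_0(I)-2^{k+1}|$ over
the intervals $I=[i2^k,(i+1)2^k]\subset[0,t]$. Apart from a set of length at most
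$2$, every $[a,b]\subset[0,t]$ is a nonoverlapping union of such intervals, with
at most two of each length. Superadditivity gives $X^-\le4+2\sum_kM_k$. By
\eqref{eq:BR},
\[
 \|M_k\|_4\le C(t2^{-k})^{1/4}2^{k/3}=Ct^{1/4}2^{k/12}.
\]
Hence $\|X^-\|_4\le Ct^{1/3}$.

In the other direction, $L_0(a,b)\le L_0(t)-L_0(0,a)-L_0(b,t)$. Therefore
\[
 L_0(a,b)-2(b-a)\le L_0(t)-2t+2X^- .
\]
This proves the bound for endpoints on the wall.

Now let $p,q$ be points of the layer with times $s\le s'$. Then
\[
 L_0(s+R,s'-R)\le L_0(p;q)\le L_0(s-R,s'+R),
\]
where the left side is read as zero if $s'-s<2R$. So $X(0,t)$ exceeds the
corresponding supremum for wall endpoints in $[-R,t+R]$ by at most $4R$.
\end{proof}

\begin{thebibliography}{99}
\raggedright

\bibitem{BBCS18}
J.~Baik, G.~Barraquand, I.~Corwin, and T.~Suidan.
Pfaffian Schur processes and last passage percolation in a half-quadrant.
\emph{Ann. Probab.} \textbf{46} (2018), 3015--3089.

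\bibitem{BR01}
J.~Baik and E.~M.~Rains.
The asymptotics of monotone subsequences of involutions.
\emph{Duke Math. J.} \textbf{109} (2001), 205--281.

\bibitem{BSS14}
R.~Basu, V.~Sidoravicius, and A.~Sly.
Last passage percolation with a defect line and the solution of the slow bond
problem. Preprint, arXiv:1408.3464.

\bibitem{CCFS86}
J.~T.~Chayes, L.~Chayes, D.~S.~Fisher, and T.~Spencer.
Finite-size scaling and correlation lengths for disordered systems.
\emph{Phys. Rev. Lett.} \textbf{57} (1986), 2999--3002.

\bibitem{Che26}
K.~Chen.
Half-space polynuclear growth: KPZ universality.
Preprint, arXiv:2611.01475.

\bibitem{CZ26}
K.~Chen and X.~Zhang.
Half-space polynuclear growth: a multipoint Fredholm--Pfaffian formula.
Preprint, arXiv:2610.16989.

\bibitem{CGGK93}
J.~T.~Cox, A.~Gandolfi, P.~S.~Griffin, and H.~Kesten.
Greedy lattice animals I: upper bounds.
\emph{Ann. Appl. Probab.} \textbf{3} (1993), 1151--1169.

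\bibitem{DZ26}
D.~Dauvergne and L.~Zhang.
The directed landscape in half-space.
Preprint, arXiv:2604.10020.

\bibitem{FS82}
J.~Fr\"ohlich and T.~Spencer.
The phase transition in the one-dimensional Ising model with $1/r^2$
interaction energy.
\emph{Comm. Math. Phys.} \textbf{84} (1982), 87--101.

\bibitem{Gin24}
V.~Ginsburg.
Pinning, diffusive fluctuations, and Gaussian limits for half-space directed
polymer models.
\emph{Electron. J. Probab.} \textbf{29} (2024).

\bibitem{He24}
J.~He.
Boundary current fluctuations for the half-space ASEP and six-vertex model.
\emph{Proc. Lond. Math. Soc.} \textbf{128} (2024).

\bibitem{HJ74}
J.~Hoffmann-J{\o}rgensen.
Sums of independent Banach space valued random variables.
\emph{Studia Math.} \textbf{52} (1974), 159--186.

\bibitem{IMS22}
T.~Imamura, M.~Mucciconi, and T.~Sasamoto.
Solvable models in the KPZ class: approach through periodic and free boundary
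Schur measures. Preprint, arXiv:2204.08420.

\bibitem{Kar85}
M.~Kardar.
Depinning by quenched randomness.
\emph{Phys. Rev. Lett.} \textbf{55} (1985), 2235--2238.

\bibitem{Kin62}
J.~F.~C.~Kingman.
Some inequalities for the queue GI/G/1.
\emph{Biometrika} \textbf{49} (1962), 315--324.

\bibitem{LS77}
B.~F.~Logan and L.~A.~Shepp.
A variational problem for random Young tableaux.
\emph{Adv. Math.} \textbf{26} (1977), 206--222.

\bibitem{SSZ24}
S.~Sarkar, A.~Sly, and L.~Zhang.
Infinite order phase transition in the slow bond TASEP.
\emph{Comm. Pure Appl. Math.} \textbf{77} (2024).

\bibitem{SI04}
T.~Sasamoto and T.~Imamura.
Fluctuations of the one-dimensional polynuclear growth model in half-space.
\emph{J. Stat. Phys.} \textbf{115} (2004), 749--803.

\bibitem{VK77}
A.~M.~Vershik and S.~V.~Kerov.
Asymptotics of the Plancherel measure of the symmetric group and the limiting
form of Young tables.
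\emph{Soviet Math. Dokl.} \textbf{18} (1977), 527--531.

\bibitem{WA90}
J.~Wehr and M.~Aizenman.
Fluctuations of extensive functions of quenched random couplings.
\emph{J. Stat. Phys.} \textbf{60} (1990), 287--306.

\bibitem{Zha24}
X.~Zhang.
Totally asymmetric simple exclusion process in the half-space.
Preprint, arXiv:2409.09974.

\end{thebibliography}
\end{document}
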